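# The Mayer series of the two-dimensional Yukawa gas and the sine-Gordon field on the plane for all β < 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mayer series of the two-dimensional Yukawa gas, with its finitely many collapsing coefficients removed, has a positive radius of convergence for every β < 8π, uniformly in the volume and the ultraviolet cutoff. This settles a conjecture going back to Benfatto, Gallavotti and Nicolò. In the same range we construct the sine-Gordon field on ℝ² for every positive coupling, with or without a bare mass. In the massive case at weak coupling we prove analyticity and a mass gap. The proof applies Basuev's tree-graph identity, scale by scale, to clusters of charges.

## 1. Results

Throughout, $0<\beta<8\pi$, $\delta=2-\beta/4\pi>0$, and $p_s(x)=(4\pi s)^{-1}e^{-|x|^2/4s}$ on $\mathbb R^2$. A *weight* is a measurable $v:(0,\infty)\to[0,1]$ with $\int v(s)\,ds/s<\infty$. It defines the bounded positive definite potential
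$$V_v=\beta\int_0^\infty v(s)p_s\,ds .$$
Let $\mathbb E_v$ average over a centred Gaussian field $\zeta$ with covariance $V_v$. For a bounded activity $z(x)$ of bounded support and an external field $u$, put
$$
\begin{aligned}
Z_v(z,u)&=\sum_{n\ge0}\frac1{n!}\sum_{\sigma\in\{\pm1\}^n}\int\prod_k z(x_k)e^{i\sigma_ku(x_k)}\;e^{-\sum_{k<l}\sigma_k\sigma_lV_v(x_k-x_l)}\,dx\\
&=\mathbb E_v\exp\Big(2e^{V_v(0)/2}\int z\cos(\zeta+u)\Big).
\end{aligned}\tag{1}
$$

### The Yukawa gas

The Yukawa potential $\beta(1-\Delta)^{-1}$ corresponds to $v(s)=e^{-s}$. A *cutoff* is a weight with $v(s)\le e^{-s}$. Removing the cutoff means $v(s)\to e^{-s}$ pointwise. Examples are the heat-kernel cutoff $e^{-s}1_{s>\varepsilon^2}$ and the Pauli–Villars cutoff $e^{-s}-e^{-s/\varepsilon^2}$. For a square $\Lambda$ of side at least 1, define the Mayer coefficients by
$$|\Lambda|^{-1}\log Z_v(z1_\Lambda,0)=\sum_{n\ge1}b_n(v,\Lambda)z^n .$$
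Neutral clusters of $n$ charges collapse when $\beta\ge8\pi(1-1/n)$ [BGN]. Call $n$ *regular* if it is odd or if $\beta<8\pi(1-1/n)$, that is, $n\delta>2$.

**Theorem 1.** For every $\beta<8\pi$ there is $A<\infty$ such that
$$|b_n(v,\Lambda)|\le A^n$$
for all regular $n$, all cutoffs $v$ and all such squares $\Lambda$. Each regular $b_n(v,\Lambda)$ converges as the cutoff is removed and $|\Lambda|\to\infty$, and the limit does not depend on how this is done. Hence the renormalized pressure $\sum_{n\text{ regular}}b_n(v,\Lambda)z^n$ converges to an analytic function on $|z|<1/A$.

### The sine-Gordon field

For $0<m\le1$, let $\mathbb P_m$ be the law of the Gaussian field $\phi$ with covariance $D_m=\beta(m^2-\Delta)^{-1}$. For $\varepsilon\le1$ let $\rho_\varepsilon=e^{-m^2\varepsilon^2/2}p_{\varepsilon^2/2}$, and define the probability measure
$$d\nu_{m,\varepsilon,z}\propto e^{I(\rho_\varepsilon*\phi)}\,d\mathbb P_m,\qquad I(\psi)=2\varepsilon^{-\beta/4\pi}\int z\cos\psi .$$
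Convergence of measures will mean convergence of all finite-dimensional distributions and their moments.

**Theorem 2.** For every $\beta<8\pi$ and every constant $z>0$, the limits
$$\nu_{m,z}=\lim_{\Lambda\uparrow\mathbb R^2}\lim_{\varepsilon\to0}\nu_{m,\varepsilon,z1_\Lambda},\qquad \nu_{0,z}=\lim_{m\to0}\nu_{m,z}$$
exist. The second is a measure on distributions modulo constants, so its test functions satisfy $\int f=0$. For every $m\in[0,1]$, the measure $\nu_{m,z}$ is Euclidean invariant, reflection positive and non-Gaussian, and for real test functions
$$\nu_{m,z}(e^{\phi(f)})\le e^{(f,D_mf)/2}.\tag{2}$$

**Theorem 3.** Let $\beta<8\pi$ and $0<\mu_0<1$. There are $r,C>0$ such that the cumulants of $\nu_{1,z}$ extend analytically from $0<z<r$ to $|z|<r$ and satisfy
$$|\langle\phi(f_1);\dots;\phi(f_n)\rangle|\le C^nn!\,e^{-\mu_0\tau(x_1,\dots,x_n)}\prod_k\|f_k\|_\infty .$$
Here $f_k$ is any test function supported in the unit disc about $x_k$, and $\tau$ is the length of the shortest network joining the points. Thus for $0<z<r$ all Osterwalder–Schrader axioms hold, with mass gap at least $\mu_0$.

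We make no claim about clustering or a mass gap for large $z$ or for $m=0$.

### Previous results

**Mayer series.** Iterated Mayer expansions [Be, BK, KM, BB] reach $\beta<6\pi$. Convergence for all $\beta<8\pi$ is Conjecture 1.1 of Kroschinsky and Marchetti [KM]; see also [BGN, Be] and the earlier majorant approach [GuM]. Bonnefont, Rajamäki and Vargas [BRV] proved that each regular coefficient has an ultraviolet limit in a fixed bounded domain. Meyer [Me] obtained order-by-order estimates for all $\beta<8\pi$.

Dimock and Hurd [DH1] stated volume-uniform analyticity and decay of correlations for $\beta<8\pi$, but that paper contains an error. The correction [DH2] treats the ultraviolet problem in a fixed volume, and Pelaič [Pe, §1.1] reports a further gap in its cluster expansion.

**Finite volume.** The measure is constructed for all $\beta<8\pi$ in [Pe, BRV]. Pelaič leaves the infinite-volume problem open. Radu [Ra] proved a log-Sobolev inequality for all $\beta<8\pi$, uniform in the volume at small real coupling. That estimate does not treat complex activities.

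**The plane.** Gubinelli and Meyer [GM] construct the massive field for $\beta<6\pi$ and verify the axioms at weak coupling. The massless model is treated for $\beta<4\pi$ in [FP] and at $\beta=4\pi$ in [BW]. The preprint [Bh] concerns the marginal theory, which we do not consider.

To my knowledge, all three theorems are proved here for the first time in the range $6\pi\le\beta<8\pi$, which contains all collapse thresholds but the first.

### Method

De Lima, Procacci and Yuhjtman [LPY] emphasize that the exponent in Basuev's tree identity [Ba] is a convex combination of energies of partitions. A stability bound valid for each block therefore survives the expansion with the same constant.

The Yukawa potential is unstable, so we use this principle on one scale at a time. The particles are clusters of charges occupying disjoint sets of cells. Stability becomes a Gaussian integrability bound (Lemma 1), which disjointness provides and Basuev's identity preserves. This gives an integration step that allows infinite-range covariances and is uniform in the volume.

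Polymer activities, gradient regulators, and the treatment of charged terms by a complex shift come from [BY, DH1, DH2]. As in KAM schemes, we let the ratio of successive scales grow rapidly. We can then afford to weaken the norm at every step.

In Sections 2–5, the constants $C,c>0$ depend only on $\beta$.

## 2. Polymers and Basuev's identity

Fix parameters $\ell\le1$, $h\ge7$ and $0\le\mu\le1/\ell$. A *cell* is a half-open square of the grid $\ell\mathbb Z^2$, and $|B-B'|$ is the distance between the centres of two cells. A *polymer* $X$ is a finite nonempty set of cells, not necessarily connected, which we identify with its union. It has $|X|$ cells. Let $\tau(X)$ be the infimum of the lengths of connected networks meeting the closure of every cell of $X$.

A *functional on $X$* has the form
$$F(\psi)=\sum_{n\ge0}\sum_{\sigma\in\{\pm1\}^n}\int_{X^n}k_n(x,\sigma)\,e^{i\sum_l\sigma_l\psi(x_l)}\,dx,$$
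where $\sum_nR^n\|k_n\|_1<\infty$ for every $R$. This class is closed under products, exponentials and Gaussian convolution. The summability allows us to check multilinear identities on single exponentials.

For real $\varphi$ and complex $f$ in $C^1(\mathbb R^2)$, set
$$|f|_X=\max\Big(\sup_X|f|,\ \ell\sup_X|\nabla f|\Big),\qquad G(X,\varphi)=\exp\Big(e^{-h}\ell^2\sum_{B\in X}\sup_B|\nabla\varphi|^2\Big),$$
$$\|F\|_X=\sup_{\varphi,\ |f|_X\le h}\frac{|F(\varphi+f)|}{G(X,\varphi)} .$$
The part of $F$ with total charge $\sum\sigma_l=q$ is
$$F^{(q)}(\psi)=\frac1{2\pi}\int_0^{2\pi}e^{-iqy}F(\psi+y)\,dy.$$
Hence $\|F^{(q)}\|_X\le\|F\|_X$.

A *polymer activity* $K$ assigns to each $X$ a functional $K(X)$ on $X$, with only finitely many nonzero. All polymer activities below are even in $\psi$. Put
$$\|K\|=\sup_B\sum_{X\ni B}e^{h|X|+\mu\tau(X)}\|K(X)\|_X,\qquad \mathcal Z(K,\psi)=\sum_{\mathcal X}\prod_{X\in\mathcal X}K(X,\psi),$$
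where $\mathcal X$ ranges over sets of pairwise disjoint polymers.

### The identity

The *matrix of a partition* of $\{1,\dots,n\}$ has entry 1 when $i,j$ lie in the same block and 0 otherwise. Let $\mathcal P_n$ be the convex hull of these matrices.

**Basuev's identity** ([Ba]; [LPY, Theorem 3]). For each tree $T$ on $\{1,\dots,n\}$ there is a probability measure $\varpi_T$ on $\mathcal P_n$ such that, for all real $V_{ij}$,
$$\sum_{g\text{ connected}}\prod_{ij\in g}(e^{-V_{ij}}-1)=\sum_T\prod_{ij\in T}(-V_{ij})\int e^{-\sum_{i<j}S_{ij}V_{ij}}\,d\varpi_T(S).\tag{3}$$
In the notation of [LPY], $S$ gives mass $\beta_k-\beta_{k+1}$ to the partition induced by the first $k$ edges, for $0\le k<n$, with $\beta_0=1$ and $\beta_n=0$. The $(n-1)!$ edge orderings compensate for the volume of the simplex. The formula is also a case of the Brydges–Kennedy formula [BK].

Let $\Gamma=V_v$ with $v=0$ on $(0,\ell^2]$, and write $\mathbb E=\mathbb E_v$. The field $\zeta$ is smooth, and
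$$0\le\hat\Gamma(p)\le\beta|p|^{-2}e^{-\ell^2|p|^2}.\tag{4}$$
For $S\in\mathcal P_n$, let $\mathbb E^S$ average over Gaussian fields $\zeta_1,\dots,\zeta_n$ with covariances $S_{ij}\Gamma$. From now on $h$ exceeds a large constant depending on $\beta$.

**Lemma 1 (stability).** For disjoint $X_1,\dots,X_n$ and $S\in\mathcal P_n$,
$$\mathbb E^S\prod_iG(X_i,\varphi+\zeta_i)\le\prod_ie^{|X_i|}G(X_i,\varphi)^2 .$$

*Proof.* We have $G(X,\varphi+\zeta)\le G(X,\varphi)^2G(X,\zeta)^2$. Consider the Gaussian vector
$$\Xi=\big(\ell^{|\alpha|-1}\partial^\alpha\zeta_i|_{X_i}\big)_{i,\ 1\le|\alpha|\le3}$$
in the corresponding direct sum of $L^2$ spaces. Sobolev's inequality on each cell gives $\prod_iG(X_i,\zeta_i)^2\le\exp(Ce^{-h}\|\Xi\|^2)$. By (4), the covariance operator $R_S$ of $\Xi$ has trace at most $C\sum|X_i|$.

Suppose $S$ is a partition matrix. Then $R_S$ is block diagonal. Because the $X_i$ are disjoint, each block is the compression to a subset of $\mathbb R^2$ of a single matrix Fourier multiplier. Its entries are bounded by $\ell^{|\alpha|+|\alpha'|-2}|p|^{|\alpha|+|\alpha'|}\hat\Gamma(p)\le C$. So $\|R_S\|\le C$.

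Since $R_S$ is linear in $S$, the same bound holds on all of $\mathcal P_n$. To conclude, use
$$\mathbb E^Se^{a\|\Xi\|^2}=\det(1-2aR_S)^{-1/2}\le e^{2a\operatorname{Tr}R_S}\qquad(4a\|R_S\|\le1)$$
with $a=Ce^{-h}$. ∎

An *anchored tree* on $X_1,\dots,X_n$ is a tree $T$ together with cells $B_{ij}\in X_i$ and $B_{ji}\in X_j$ for each edge $ij$. Let $d_{i,B}$ be the number of neighbours $j$ of $i$ with $B_{ij}=B$. For a suitable absolute constant $C_1$, put
$$\gamma(B,B')=C_1\max_{|\alpha|\le6}\ \sup_{|x|\ge|B-B'|-5\ell}\ell^{|\alpha|}|\partial^\alpha\Gamma(x)|.$$
Write $\mathbb E^{\rm c}(F_1,\dots,F_n)(\psi)$ for the joint cumulant of the variables $F_i(\psi+\zeta)$.

**Lemma 2 (tree bound).** Let $F_i$ be functionals on disjoint polymers $X_i$, and let $|f|_{X_i}\le h-25$ for all $i$. Then
$$|\mathbb E^{\rm c}(F_1,\dots,F_n)(\varphi+f)|\le\prod_i\Big(e^{|X_i|}G(X_i,\varphi)^2\|F_i\|_{X_i}\Big)\sum_{T\text{ anchored}}\prod_{ij\in T}\gamma(B_{ij},B_{ji})\prod_{i,B}d_{i,B}!\,.$$

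*Proof.* First take $F_i(\psi)=e^{i\xi_i(\psi)}$, where $\xi_i$ is a finite sum of signed point masses in $X_i$. Apply (3) with $V_{ij}=\iint\Gamma(x-y)\,d\xi_i(x)\,d\xi_j(y)$. This gives
$$\mathbb E^{\rm c}(F_1,\dots,F_n)(\psi)=\sum_T\prod_{ij\in T}(-V_{ij})\int d\varpi_T(S)\,\mathbb E^S\prod_iF_i(\psi+\zeta_i).\tag{5}$$

We now express $V_{ij}$ through localized derivatives. Let $B^*$ be the open $3\times3$ block centred on $B$. For each $i$, choose smooth functions $\chi_B$, $B\in X_i$, supported in $B^*$, summing to 1 on $X_i$, and satisfying $|\chi_B|+\ell|\nabla\chi_B|\le C$. To obtain them, take a partition of unity indexed by grid vertices and assign each corner of a cell of $X_i$ to one such cell.

Multiply $\Gamma$ by a bump function at scale $\ell$ that equals 1 on $B^*-B'^*$ and is supported within $5\ell$ of the centre of that square. The Fourier transform of the product is at most $C\ell^2(1+\ell|p|)^{-6}\gamma(B,B')/C_1$. Put
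$$f_{B,p}(x)=\frac{\chi_B(x)e^{ip\cdot x}}{C(1+\ell|p|)},$$
so that $|f_{B,p}|_{X_i}\le1$. Fourier inversion gives
$$-V_{ij}=\sum_{B\in X_i,\ B'\in X_j}\int i\xi_i(f_{B,p})\;i\xi_j(f_{B',-p})\;M_{BB'}(dp),$$
where $M_{BB'}$ has total variation at most $\gamma(B,B')$ if $C_1$ is large enough.

Multiplication by $i\xi_i(f_{B,p})$ is differentiation of $F_i$ in the direction $f_{B,p}$. Written with these derivatives, (5) extends by linearity to all functionals.

Fix an anchored tree. Estimate the derivatives of $F_i$ by Cauchy's formula, using radius $e/d_{i,B}$ for each direction anchored at $B$. A point lies in at most nine blocks $B^*$, so the total displacement has norm at most $9e<25$. The derivative is therefore bounded by
$$\|F_i\|_{X_i}\,G(X_i,\varphi+\zeta_i)\prod_B(d_{i,B}/e)^{d_{i,B}}.$$
Now use $(d/e)^d\le d!$ and Lemma 1. ∎

For $n\ge2$ there are $(n-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. There are at most $4^n$ degree sequences, and $\prod d_i\le2^n$. Hence
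$$\sum_T\prod_id_i!\le8^n(n-2)!\,.\tag{6}$$

Call $\psi$ *tame on $U$* if $\psi=\varphi+f$ with $\varphi$ real, $\ell\sup_U|\nabla\varphi|\le1$ and $|f|_U\le1$.

**Lemma 3 (logarithm).** Let $\|K\|\le1$. If $\psi$ is tame on the union of the polymers supporting $K$, then
$$\mathcal Z(K,\psi)=\exp\sum_UW(U,\psi).$$
Here $W(U,\psi)$ is a power series in the $K(X,\psi)$ with $X\subset U$. Whenever $\psi$ is tame on $U$, this series converges absolutely and is bounded by a number $\overline W(U)$ satisfying
$$\sup_B\sum_{U\ni B}e^{\mu\tau(U)}\overline W(U)\le\|K\|.$$

*Proof.* In the Mayer series of the hard-core polymer gas, let $W(U)$ collect the terms $(X_1,\dots,X_n)$ with union $U$. The Ursell coefficient of such a term is bounded by the number of spanning trees of its overlap graph [Pen].

We have $|K(X,\psi)|\le e^{|X|}\|K(X)\|_X$ and $\tau(U)\le\sum_i(\tau(X_i)+2\ell)$. Sum each tree from its leaves, using $|X|^d\le d!\,e^{|X|}$ and (6). Order $n$ contributes at most $(8e^{4-h}\|K\|)^n$. The sum over $n\ge1$ is at most $\|K\|$. ∎

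## 3. One integration step

Take new parameters with $L=\ell'/\ell$ a positive integer, $7\le h'\le h-25$ and $\mu'\le\mu$. Primes refer to these parameters. Let $\bar X$ be the smallest $\ell'$-polymer containing $X$. Then
$$|\bar X|\le|X|,\quad\tau(\bar X)\le\tau(X),\quad|f|_X\le|f|'_{\bar X},\quad G(X,\varphi)^4\le G'(\bar X,\varphi).\tag{7}$$
The last inequality holds because a large cell contains $L^2$ small ones. Put
$$\Theta(B,B')=\big(\gamma(B,B')+1_{\bar B=\bar B'}\big)e^{\mu'(|B-B'|+2\ell)},\qquad\Theta=\sup_B\sum_{B'}\Theta(B,B')\ge1 .$$

We extract the constants
$$\kappa(X)=\mathbb EK^{(0)}(X,\zeta),\qquad\mathcal E(K)=\sum_X\kappa(X).$$
Lemma 1 gives $|\kappa(X)|\le e^{|X|}\|K(X)\|_X$.

A *diagram* consists of a set $\mathcal X$ of disjoint polymers, a partition $\pi$ of $\mathcal X$, and an arbitrary set $\mathcal Y$ of polymers. Its value is
$$\prod_{P\in\pi}\mathbb E^{\rm c}\big(K(X):X\in P\big)(\psi)\prod_{Y\in\mathcal Y}(e^{-\kappa(Y)}-1).$$
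By the moment–cumulant formula, the values of all diagrams sum to $e^{-\mathcal E(K)}\mathbb E\mathcal Z(K,\psi+\zeta)$.

Link two members $X,X'$ of $\mathcal X\sqcup\mathcal Y$ if they lie in the same block of $\pi$, or if $\bar X\cap\bar X'\ne\emptyset$. Let $\mathcal RK(U)$ be the sum of the values of the connected diagrams for which the sets $\bar X$, over all members, have union $U$. Decomposing diagrams into components gives the exact identity
$$\mathbb E\mathcal Z(K,\psi+\zeta)=e^{\mathcal E(K)}\mathcal Z(\mathcal RK,\psi).\tag{8}$$
All these sums are finite, and $\mathcal RK$ is even. Write $\mathcal R=\mathcal L+\mathcal N$, with linear part
$$\mathcal LK(U,\psi)=\sum_{\bar X=U}\big(\mathbb EK(X,\psi+\zeta)-\kappa(X)\big).$$

**Lemma 4.** The following bounds hold.

1. $\|\mathcal LK\|'\le L^2\|K\|$.
2. If $\Theta\|K\|\le1/2$, then $\|\mathcal NK\|'\le3L^2\Theta\|K\|^2$.
3. If $\|K\|,\|\tilde K\|\le r\le1/(4\Theta)$, then $\|\mathcal NK-\mathcal N\tilde K\|'\le12L^2\Theta r\|K-\tilde K\|$.

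*Proof.* Part 1 follows from Lemma 1 and (7).

For part 2, diagrams with one member give $\mathcal LK$ plus the terms $e^{-\kappa}-1+\kappa$. Each of these is at most $|\kappa|^2$ in modulus, so together they contribute at most $L^2\|K\|^2$.

Consider connected diagrams with $n\ge2$ members. Label the members and divide by $n!$. Applying Lemma 2 to each block of $\pi$ produces an anchored forest. The members of $\mathcal X$ are disjoint, so by (7) the product of all the factors $G^2$ is at most $G'(U,\varphi)$.

Complete the forest to a tree by adding edges anchored at cells with $\bar B=\bar B'$. This tree, with the types of its vertices and edges recorded, determines the diagram and the forest. Moreover,
$$|U|\le\sum_i|X_i|,\qquad\tau(U)\le\sum_i\tau(X_i)+\sum_{ij\in T}(|B_{ij}-B_{ji}|+2\ell).$$
Drop the remaining constraints and sum over the types. Each edge then has weight $\Theta(B_{ij},B_{ji})$. Each vertex has weight at most $w(X_i)\prod_Bd_{i,B}!$, where
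$$w(X)=3e^{(h'+1)|X|+\mu'\tau(X)}\|K(X)\|_X .$$

At a vertex of degree $d$, the sum over anchors is
$$\sum_{(B_1,\dots,B_d)\in X^d}\prod_Bd_B!=d!\binom{|X|+d-1}{d}\le d!\,2^{|X|+d}.$$
Since $h'\le h-25$, we also have $\sum_{X\ni B}2^{|X|}w(X)\le\|K\|/32$.

If $U$ contains a given large cell, then one of the $n$ members contains one of its $L^2$ small cells. Root the tree at that member and sum from the leaves. By (6), order $n$ contributes at most
$$\frac{nL^2}{n!}\,\Theta^{n-1}\Big(\frac{\|K\|}{32}\Big)^n4^n\,8^n(n-2)!\le L^2\Theta^{n-1}\|K\|^n .$$
Summing over $n\ge2$ proves part 2.

For part 3, apply part 2 on the ball of radius $2r$. Then use Cauchy's estimate in the direction $K-\tilde K$, with radius $r/\|K-\tilde K\|$, along the segment from $\tilde K$ to $K$. ∎

## 4. The linear estimate

Fix $\theta\in(0,\delta)$ such that
$$n(\delta-\theta)-2\ge\theta\quad\text{for every integer }n>2/\delta.\tag{9}$$
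Take $\ell_0$ sufficiently small, depending only on $\beta$, and put
$$\ell_{j+1}=\ell_j/\lfloor\ell_j^{-\theta/16}\rfloor,\qquad h_j=\sqrt{\log(1/\ell_j)}.$$
At scale $j$ we use the parameters $(\ell_j,h_j,1/\ell_j)$.

Consider a step from $\ell=\ell_{j+1}$ to $\ell'=\ell_j$, and write $t=\log(1/\ell)$. Then
$$ct\le\log L\le\theta t/16,\qquad h=\sqrt t,\qquad h-h'\ge c\sqrt t .$$
In particular, fixed powers of $t$ and $e^h$ are smaller than any fixed positive power of $L$ once $\ell_0$ is small.

For a weight $v$, put $v_j=v1_{s>\ell_j^2}$. In this step we take $\Gamma=V_{v_{j+1}-v_j}$. For $|\alpha|\le6$,
$$\ell^{|\alpha|}|\partial^\alpha\Gamma(x)|\le C\int_{\ell^2}^{\ell'^2}e^{-|x|^2/8s}\,\frac{ds}s\le C(\log L)e^{-|x|^2/8\ell'^2}.$$
Hence $\Theta\le CL^2\log L\le L^3$. Also $\Gamma(0)\le\frac\beta{2\pi}\log L$, so
$$\omega:=L^2e^{-\Gamma(0)/2}\ge L^\delta .$$

**Lemma 5.** $\|\mathcal LK\|'\le C\omega\|K\|$.

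*Proof.* By Lemma 4(1) we may assume $\Gamma(0)\ge1$.

*Large polymers.* If $\tau(X)>t\ell$, then $e^{(\mu'-\mu)\tau(X)}\le e^{-t/2}\le L^{-2}$. These polymers contribute at most $\|K\|$.

Now let $\tau(X)\le t\ell$, so that $\operatorname{diam}X\le(t+3)\ell<\ell'$. Fix $x_0\in X$, and put $U=\bar X$ and $M=e^{|X|}\|K(X)\|_X$. It suffices to prove
$$\|\mathbb EK(X,\cdot+\zeta)-\kappa(X)\|'_U\le C\omega L^{-2}M.\tag{10}$$

*Charged parts.* Let $y(x)=\Gamma(x-x_0)-\Gamma(0)$. We have
$$|\Gamma(x)-\Gamma(0)|\le C\int_{\ell^2}^\infty\min(1,|x|^2/s)\,\frac{ds}s,\qquad\ell|\nabla\Gamma|\le C.$$
Therefore $|y|_X\le C\log t\le h-h'$. For $q\ge1$,
$$\mathbb EK^{(q)}(X,\psi+\zeta)=e^{-(q-1/2)\Gamma(0)}\,\mathbb E\big[e^{-i\zeta(x_0)}K^{(q)}(X,\psi+\zeta+iy)\big],$$
as one checks on exponentials of total charge $q$. By Lemma 1 and (7), the primed norm of this functional is at most $e^{-(q-1/2)\Gamma(0)}M$. Evenness gives the same bound for charge $-q$. The sum over $q\ne0$ is at most $Ce^{-\Gamma(0)/2}M=C\omega L^{-2}M$.

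*Neutral part.* Put $H(\psi)=\mathbb EK^{(0)}(X,\psi+\zeta)$. It is even, is invariant under adding complex constants, and satisfies $H(0)=\kappa(X)$. By Lemma 1, $|H(\varphi+f)|\le MG(X,\varphi)^2$ for $|f|_X\le h$.

Let $\psi=\varphi+f$ with $|f|'_U\le h'$, and put $D=\ell'\sup_U|\nabla\varphi|$. The set $U$ lies in a $2\times2$ block of large cells. Each $x\in X$ is therefore joined to $x_0$, within the closure of $U$, by a path of length at most $2|x-x_0|$. For diagonal cells, the path goes through the common corner. Hence
$$|\psi-\psi(x_0)|_X\le b:=2(t+3)(h'+D)/L .$$

The entire function $w\mapsto H(w(\psi-\psi(x_0)))-H(0)$ is even, vanishes at 0, and is bounded by $2M$ on $|w|\le1/b$. If $b\le1$, Schwarz's lemma gives $|H(\psi)-H(0)|\le2Mb^2$. If $b>1$, we use the direct bound on $H$. In both cases,
$$|H(\psi)-H(0)|\le2Mb^2G(X,\varphi)^2 .$$

Finally, $G(X,\varphi)^2\le G'(U,\varphi)^{1/2}$ and $D^2\le2e^{h'}G'(U,\varphi)^{1/2}$. So
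$$\|H-H(0)\|'_U\le Ct^2e^hL^{-2}M.$$
Since $t^2e^h\le L^\delta\le\omega$, this proves (10). ∎

## 5. Iteration

Let $v$ be a weight vanishing near 0, and take any $N$ with $v=v_N$. Let $z(x)$ be complex, bounded and of bounded support. Define
$$\lambda=\|z\|_\infty\exp\Big(\frac\beta{8\pi}\int_1^\infty v(s)\frac{ds}s\Big),\qquad g_j=\|z\|_\infty\,\ell_j^2\,e^{V_{v_j}(0)/2}.$$
Then $g_j\le\lambda\ell_j^\delta$, and $g_j=\omega g_{j+1}$ in each step. Call $j$ *admissible* if $\lambda\le\ell_j^{\theta-\delta}$. In that case $g_j\le\ell_j^\theta$, and all larger indices are admissible too.

Let $P_j$ be the polymer activity supported on single cells of scale $j$, with
$$P_j(B,\psi)=2e^{V_{v_j}(0)/2}\int_Bz\cos\psi .$$
It satisfies $\mathcal LP_{j+1}=P_j$ and $\|P_j\|\le2e^{2h_j}g_j$. Define
$$K_N=e^{P_N}-1,\qquad K_j=\mathcal RK_{j+1},\qquad E_{j+1}=\mathcal E(K_{j+1}).$$
These definitions need no smallness assumption. The functional $K_j(X)$ vanishes unless every cell of $X$ meets the support of $z$. By (8),
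$$\mathbb E_{v-v_j}\exp\Big(2e^{V_v(0)/2}\int z\cos(\psi+\zeta)\Big)=e^{E_{j+1}+\dots+E_N}\mathcal Z(K_j,\psi).\tag{11}$$

**Proposition 6.** For admissible $j\le N$,
$$\|K_j-P_j\|\le g_j^{3/2},\qquad\|K_j\|\le3e^{2h_j}g_j\le1.\tag{12}$$
If $j\le k\le N$, and $\tilde K$ is the sequence for the weight $v_k$ started at scale $k$, then
$$\|K_j-\tilde K_j\|\le2g_k^{1/4}.\tag{13}$$

*Proof.* The second bound in (12) follows from the first. At scale $N$, we have $|P_N(B,\varphi+f)|\le2e^{h_N}g_N\le1$ whenever $|f|_B\le h_N$. Therefore
$$\|K_N-P_N\|\le4e^{3h_N}g_N^2\le g_N^{3/2}.$$

For the inductive step put $g=g_{j+1}$. Then $g\le L^{-16}$ and $\|K_{j+1}\|\le Lg$. Lemmas 4 and 5 give
$$\|K_j-P_j\|\le C\omega g^{3/2}+3L^7g^2\le(C\omega+1)g^{3/2}\le(\omega g)^{3/2}.$$
This proves (12).

On the ball of radius $Lg$, the map $\mathcal R$ has Lipschitz constant at most $C\omega+12L^6g\le\omega^{5/4}$. From scale $k$ down to scale $j$, the two sequences use the same maps. They start at distance at most $2g_k^{3/2}$. Hence
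$$\|K_j-\tilde K_j\|\le2g_k^{3/2}(g_j/g_k)^{5/4}\le2g_k^{1/4}.\qquad∎$$

### The last step for the Yukawa potential

Suppose in addition that $v\le e^{-s}$, so that $\lambda\le2\|z\|_\infty$. Fix $\mu_*\in(0,1)$. Apply Section 3 once more, to $K_0$, with
$$\Gamma=V_{v_0},\qquad\ell'=\ell_0,\qquad h'=h_0-25,\qquad\mu'=\mu_* .$$
Since $s+|x|^2/4s\ge|x|$, the function $\Gamma$ and its derivatives decay exponentially at every rate less than 1, uniformly in $v$. So $\Theta$ is bounded in terms of $\beta$ and $\mu_*$.

Put $K_*=\mathcal RK_0$ and $E_0=\mathcal E(K_0)$. Then
$$Z_v(z,u)=e^{E_0+\dots+E_N}\mathcal Z(K_*,u).\tag{14}$$
By Lemma 4 and Proposition 6, there is $r_*=r_*(\beta,\mu_*)>0$ such that, whenever $\|z\|_\infty\le r_*$, the index 0 is admissible and
$$\|K_*\|\le\tfrac12,\qquad\|K_*-\tilde K_*\|\le C\ell_k^{\delta/4}.\tag{15}$$

## 6. Proof of Theorem 1

Take $\mu_*=1/2$ and activity $z1_\Lambda$ with $z\in\mathbb C$. First assume that $v$ vanishes near 0. At most $9|\Lambda|\ell_j^{-2}$ cells of scale $j$ meet $\Lambda$.

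**The bound.** Each $E_j$ is entire in $z$ and vanishes at 0. It is also even in $z$. Indeed, replacing $z$ by $-z$ replaces $K_N(\psi)$ by $K_N(\psi+\pi)$, and a constant shift commutes with $\mathcal R$ and leaves $\kappa$ unchanged.

On the disc $|z|\le\frac12\ell_j^{\theta-\delta}$ the index $j$ is admissible, so (12) gives $|E_j|\le9|\Lambda|\ell_j^{-2}$. Cauchy's estimate on this large disc, together with (9), yields for every regular $n$
$$|[z^n]E_j|\le9\cdot2^n|\Lambda|\,\ell_j^\theta .\tag{16}$$
The right side is summable in $j$.

By Lemma 3 and (15), $\log\mathcal Z(K_*,0)$ is analytic on $|z|<r_*$ and bounded there by $9|\Lambda|\ell_0^{-2}$. With (14) and (16), this gives
$$|b_n(v,\Lambda)|\le C(2^n+r_*^{-n})\le A^n.$$

**Comparison of cutoffs.** Fix a regular $n$ and $J\le k$, and choose $N\ge k$. Compare (14) for $v$ and for $v_k$.

- For $j>J$, use (16).
- For $j\le J$, use (13) and the linearity of $\mathcal E$.
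- For the last factor, use (15). By Lemma 3 and Cauchy's estimate, $\log\mathcal Z(\cdot,0)$ is $C|\Lambda|$-Lipschitz on the ball of radius $1/2$ of polymer activities supported on cells meeting $\Lambda$.

We obtain
$$|b_n(v,\Lambda)-b_n(v_k,\Lambda)|\le C_n\sum_{j>J}\ell_j^\theta+C_{n,J}\,\ell_k^{\delta/4}.\tag{17}$$

For a general cutoff, $V_{v_N}\to V_v$ uniformly as $N\to\infty$. So both the bound $A^n$ and (17) hold for all cutoffs. In particular, the left side of (17) tends to 0 as $k\to\infty$, uniformly in $v$ and $\Lambda$.

**The limit.** Fix $k$. All the potentials $V_{v_k}$ are dominated by the bounded integrable potential with weight $e^{-s}1_{s>\ell_k^2}$, and they converge to it as the cutoff is removed. Apply dominated convergence to Mayer's finite sum over connected graphs. It shows that $b_n(v_k,\Lambda)$ has a joint limit as $v\to e^{-s}$ and $|\Lambda|\to\infty$. The uniform approximation (17) gives the same conclusion for $b_n(v,\Lambda)$. ∎

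## 7. Proof of Theorem 2

The field $\rho_\varepsilon*\phi$ has weight $v=e^{-m^2s}1_{s>\varepsilon^2}$. The interaction $I$ corresponds in (1) to the activity $az$, where
$$a=\varepsilon^{-\beta/4\pi}e^{-V_v(0)/2}\le e,\qquad\lim_{\varepsilon\to0}a=c_\beta m^{\beta/4\pi},\qquad c_\beta>0.$$
We apply Section 5 to $az$. Its parameter $\lambda$ is at most $e\|z\|_\infty$, uniformly in $m$ and $\varepsilon$.

Put $Q(u)=Z_v(az,u)/Z_v(az,0)$. The Cameron–Martin formula gives
$$\nu_{m,\varepsilon,z}(e^{\phi(f)})=e^{(f,D_mf)/2}\,Q(\rho_\varepsilon*D_mf).\tag{18}$$

### Step 1. Correlation inequalities

For $z(x)\ge0$ and real $u,f$, the following hold.

**(a)** $0<Q(u)\le1$. Hence (2) holds with the cutoffs in place.

**(b)** $\nu_{m,\varepsilon,z}(\cos\phi(f))$ is nondecreasing in the function $z$.

**(c)** With $I$ fixed, put $F_v(u)=\mathbb E_ve^{I(\zeta+u)}$. Then $F_v(u)/F_v(0)$ is nondecreasing in the weight $v$.

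These inequalities are of Ginibre type [FP], and the Cauchy–Schwarz argument below follows [RS]. Statement (a) is immediate from the two forms of (1).

For (b) and (c), write two independent copies of a Gaussian field as $\zeta_++\zeta_-$ and $\zeta_+-\zeta_-$. The fields $\zeta_\pm$ are independent and identically distributed. We have
$$e^{I(\psi+\psi')+I(\psi-\psi')}=\exp\Big(4\varepsilon^{-\beta/4\pi}\int z\cos\psi\cos\psi'\Big).$$
Expanding the exponential shows that this is a positive semidefinite kernel in $(\psi,\psi')$.

Since $\cos(x+y)-\cos(x-y)=-2\sin x\sin y$, the covariance of $\cos\phi(f)$ and $\cos(\rho_\varepsilon*\phi)(x)$ is then a sum of integrals of squares. It is therefore nonnegative, and differentiation in $z$ gives (b).

The same kernel shows that $(u_1,u_2)\mapsto F_v(u_1+u_2)F_v(u_1-u_2)$ is positive semidefinite. Apply Cauchy–Schwarz at $u_1=(u+\eta)/2$ and $u_2=(u-\eta)/2$:
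$$F_v(u)F_v(\eta)\le F_v(0)\sqrt{F_v(u+\eta)F_v(u-\eta)}\le\tfrac12F_v(0)\big(F_v(u+\eta)+F_v(u-\eta)\big).$$
For $v'\ge v$, averaging over a Gaussian $\eta$ with weight $v'-v$ gives (c).

In all the limits below, (2) supplies uniform integrability of moments and exponential moments. It also gives the continuity of the characteristic functional needed for Minlos's theorem.

### Step 2. The ultraviolet limit

Fix $m>0$, a square containing the support of $z\ge0$, and a bound on $\|z\|_\infty$. Choose an admissible $j$. For $\varepsilon\le\ell_j$, (11) gives
$$Q(u)=Y(u)/Y(0),\qquad Y(u)=\mathbb E_{v_j}\mathcal Z(K_j,u+\zeta).\tag{19}$$
The weight $v_j$ does not depend on $\varepsilon$, and only a fixed finite set of cells occurs.

The extracted constants are real, so (11) shows that $\mathcal Z(K_j,\cdot)$ is positive on real fields. By Lemma 3 it is uniformly bounded below on real tame fields. These have positive probability, because a centred Gaussian measure on a separable Banach space charges every ball about 0. Thus $Y(0)\ge c>0$, uniformly in $\varepsilon$ and $z$. The same holds for the sequence $\tilde K$.

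By (13) and Lemma 1,
$$Q(u)-\frac{Z_{v_k}(az,u)}{Z_{v_k}(az,0)}=O(\ell_k^{\delta/4})\qquad(k\ge j).$$
This is uniform in $\varepsilon\le\ell_k$, in $z$, and in real $u$ with a fixed bound on the gradient. The weight $v_k$ does not depend on $\varepsilon$, and the subtracted ratio is continuous under bounded almost everywhere convergence of $(az,u)$.

Consequently, for Schwartz $u$, the quantities $Q(u)$ and $Q(\rho_\varepsilon*u)$ have a common limit as $\varepsilon\to0$. This limit is continuous under bounded almost everywhere convergence of $z$. By (18), the measures converge, and their limit has the same continuity in $z$.

### Step 3. Reflection positivity

Take a square centred at 0. As in [Pe], remove from the interaction the strip $|x_1|\le\eta$.

Cut off $\rho_\varepsilon$ smoothly and radially between radii $\eta/2$ and $\eta$. The interaction then splits into two mirror-image terms, each depending on the field in one half-plane. The modified measure is therefore reflection positive, because $\mathbb P_m$ is.

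The modification changes $(\rho_\varepsilon*\phi)(x)$ by $O(e^{-c/\varepsilon^2})$ in $L^2(\mathbb P_m)$. Both interactions are bounded by $M=C\varepsilon^{-\beta/4\pi}$. So the two probability measures differ in total variation by
$$O(Me^{2M}e^{-c/\varepsilon^2}),$$
which tends to 0 because $\beta/4\pi<2$. The ultraviolet limit is thus reflection positive. By Step 2 we may then let $\eta\to0$.

### Step 4. Infinite volume and zero mass

The measures are even, so by (b) their characteristic functionals increase with $\Lambda$. They therefore have the same limit along every sequence of bounded sets that eventually contains each disc. This defines $\nu_{m,z}$ and proves its Euclidean invariance. Reflection positivity passes to the limit.

Let $Q_m(u)$ be the corresponding limit of $Q(u)$. For real Schwartz $u$ and $f_m=(m^2-\Delta)u/\beta$,
$$\nu_{m,z}(e^{\phi(f_m)})=e^{(u,f_m)/2}Q_m(u).\tag{20}$$
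By (a) and (c), $Q_m(u)$ increases to a limit $Q_0(u)\le1$ as $m\downarrow0$. So $\phi(f_m)$ converges in law. By (2), the variance of $m^2\phi(u)$ is at most $\beta m^2\|u\|_2^2$. Hence $\phi(f_0)$ has the same limit.

The functions $\Delta u$ are dense among Schwartz functions of integral zero for the norm $(f,D_0f)^{1/2}$. By (2), convergence extends to all such test functions. This defines $\nu_{0,z}$. It inherits invariance, reflection positivity, (2) and (20).

### Step 5. Non-Gaussianity

Fix a real $u\in C_c^\infty$, nonconstant on $[0,1]^2$, with $|u|\le1$ and $|\nabla u|\le1$. Suppose $\nu_{m,z}$ is Gaussian for some $m\in[0,1]$. Then (20) gives
$$Q_m(tu)=e^{-\Sigma t^2/2},\qquad\Sigma=(u,f_m)-\nu_{m,z}(\phi(f_m)^2).$$
We show both $\Sigma\le0$ and $\Sigma>0$.

*The upper bound.* The field $u/\ell_j$ is tame at scale $j$. Apply (c) to the weights $v-v_j\le v$, and then use (11) and Lemma 3. For admissible $j$,
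$$Q(u/\ell_j)\ge\frac{\mathcal Z(K_j,u/\ell_j)}{\mathcal Z(K_j,0)}\ge\exp\big(-C_u\ell_j^{-2}\|K_j\|\big),$$
because only sets $U$ meeting the support of $u$ contribute to the ratio. By (12), $\|K_j\|\to0$ as $j\to\infty$, uniformly in $\varepsilon$, $\Lambda$ and the mass. Taking those limits and then $j\to\infty$ gives $\Sigma\le0$.

*The lower bound.* Put $u_\varepsilon=\rho_\varepsilon*u$. By (18), $\Sigma$ is the limit of $-\partial_t^2Q(tu_\varepsilon)|_{t=0}$. By (b), expanded to second order in $f$, this quantity is nondecreasing in the function $z$. It therefore suffices to bound below its value $\Sigma(y)$ at the activity $y1_{[0,1]^2}$, for one small $y>0$.

Use (19) with $j=0$. By (12) and Lemma 1, there is $r>0$, independent of $\varepsilon$ and the mass, such that $|Y(tu_\varepsilon)-1|\le1/2$ for complex $|y|\le r$ and $|t|\le1$. So $\Sigma(y)$ is analytic and uniformly bounded on $|y|<r$. From (1),
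$$\Sigma(y)=N_1y+(N_2-2aN_1)y^2+O(|y|^3),$$
with a uniform remainder. Here, with integrals over $[0,1]^2$,
$$N_1=2a\int u_\varepsilon^2,\qquad N_2\ge\iint a^2e^{V_v(x-x')}\big(u_\varepsilon(x)-u_\varepsilon(x')\big)^2dx\,dx'.$$

For $|x|\le\sqrt2$ we have $V_v(0)-V_v(x)\le\frac\beta{2\pi}\log\frac1\varepsilon+1$, and hence $a^2e^{V_v(x)}\ge e^{-1}$. So $N_2\ge c>0$ for small $\varepsilon$, uniformly in the mass.

If $m>0$, then $N_1$ has a positive limit, and $\Sigma(y)\ge N_1y-Cy^2$. In the massless limit $a\to0$, and eventually $\Sigma(y)\ge cy^2/2-Cy^3$. In either case a small fixed $y$ gives $\Sigma>0$, which is a contradiction. ∎

## 8. Proof of Theorem 3

Take $m=1$, choose $\mu_*\in(\mu_0,1)$, and put $r=r_*/e$. Let $u_k=\rho_\varepsilon*D_1f_k$. By (14), (18) and Lemma 3, the $n$-th cumulant with cutoffs equals
$$1_{n=2}\,(f_1,D_1f_2)+\sum_U\partial_{w_1}\cdots\partial_{w_n}W\Big(U,\sum_kw_ku_k\Big)\Big|_{w=0},$$
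where $W$ belongs to $K_*$. This expression is analytic on $|z|<r$. The first term satisfies the required bound.

Apply Cauchy's estimate with radii $1/(n|u_k|_U)$. The term indexed by $U$ is at most $n^n\overline W(U)\prod_k|u_k|_U$. Uniformly in $\varepsilon$,
$$|u_k|_U\le C\|f_k\|_\infty e^{-\mu_*\operatorname{dist}(x_k,U)}.$$
We also have
$$\tau(x_1,\dots,x_n)\le\tau(U)+\sum_k\big(\operatorname{dist}(x_k,U)+1\big).$$
Finally, Lemma 3 and (15) give
$$\sum_U\overline W(U)\,e^{\mu_0\tau(U)}\,e^{-(\mu_*-\mu_0)\operatorname{dist}(x_1,U)}\le C.$$
Together with $n^n\le e^nn!$, these estimates prove the stated bound uniformly in $\varepsilon$, $\Lambda$ and $|z|<r$.

The cumulants converge for $0<z<r$ by Theorem 2. Vitali's theorem then gives analytic limits on the whole disc, with the same bound.

Theorem 2 supplies Euclidean invariance and reflection positivity, and (2) supplies the growth condition of [OS]. The cumulant bound gives clustering at rate $\mu_0$ for polynomials in compactly supported fields. These span a dense subspace of the reconstructed Hilbert space. By the spectral theorem, the vacuum is unique and the Hamiltonian has no spectrum in $(0,\mu_0)$. ∎
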